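\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\newcommand{\snorm}[1]{\lVert#1\rVert}
\newcommand{\tnorm}[1]{\lVert#1\rVert_{\R/\Z}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Polylogarithmic Bounds for Szemer\'edi's Theorem with Power Differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $r_{k,\ell}(N)$ be the maximum size of a subset of $\{1,\ldots,N\}$ containing no $k$-term arithmetic progression whose common difference is a positive $\ell$th power. For all $k$ and $\ell$ we prove that
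\[r_{k,\ell}(N)\ll N(\log N)^{-c_{k,\ell}}\]
with $c_{k,\ell}>0$. We obtain a saving of the same shape for nonsingular matrix patterns with any number of points. The proof shows that Gowers dual functions become almost constant on long progressions at polynomial cost, and uses this to build dense models at every scale.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Write $[N]=\{1,\ldots,N\}$, and let $r_{k,\ell}(N)$ be the maximum size of a set $A\subseteq[N]$ that contains no progression
\[x,\ x+y^\ell,\ \ldots,\ x+(k-1)y^\ell\qquad(x,y\in\Z,\ y\ge1).\]
For $\ell=1$ this is the function $r_k(N)$ of Szemer\'edi's theorem \cite{Sze75}, and $r_k(N)\le r_{k,\ell}(N)$ for every $\ell$. Gowers \cite{Gow01} proved that
\begin{equation}\label{eq:gowers}
r_k(N)\le N(\log\log N)^{-2^{-2^{k+9}}}.
\end{equation}
A power of $\log N$ was saved by Heath-Brown \cite{Hea87} and Szemer\'edi \cite{Sze90} for $k=3$, and by Green and Tao \cite{GT17} for $k=4$. For $k\ge5$, Leng, Sah, and Sawhney \cite{LSS24} obtained
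\begin{equation}\label{eq:lss}
r_k(N)\ll_k N\exp(-(\log\log N)^{c_k})
\end{equation}
with $c_k\in(0,1)$. A recent preprint of OpenAI \cite{OAI26} extends the quasipolynomial bound of Kelley and Meka \cite{KM23} from $k=3$ to each fixed $k$:
\begin{equation}\label{eq:oai}
r_k(N)\ll_k N\exp(-c_k(\log N)^{\eps_k}).
\end{equation}

Much less is known when $\ell\ge2$. The estimate $r_{k,\ell}(N)=o(N)$ is a case of the theorem of Bergelson and Leibman \cite{BL96}, and quantitative work on $k=2$ goes back to S\'ark\"ozy \cite{Sar78}. For general $k$, the best bound that we have found in the literature is that of Prendiville \cite{Pre17},
\[r_{k,\ell}(N)\ll_{k,\ell}N(\log\log N)^{-c_{k,\ell}}.\]
Altman and Sawhney \cite{AS25} treat more general polynomial differences by transference from Szemer\'edi's theorem, with iterated logarithms in the bounds. One cannot simply insert \eqref{eq:oai} into such an argument to save a power of $\log N$: powers are biased in residue classes, and the $W$-trick that removes the bias costs a logarithm.

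Our main theorem strengthens \eqref{eq:lss} in both the bound and the conclusion.

\begin{theorem}\label{thm:main}
For all $k\ge3$ and $\ell\ge1$ there is $c_{k,\ell}>0$ such that, for $N\ge2$,
\[r_{k,\ell}(N)\le2N(\log N)^{-c_{k,\ell}}.\]
\end{theorem}

The argument also works in higher dimensions.

\begin{theorem}\label{thm:matrix}
Let $M_1,\ldots,M_k$ be integer $n\times n$ matrices with $\det(M_i-M_j)\ne0$ for $i\ne j$. There is $c>0$, depending only on these matrices, with the following property. If $N\ge2$ and $A\subseteq[N]^n$ contains no configuration $x+M_1y,\ldots,x+M_ky$ with $x\in\Z^n$ and $y\in\Z^n\setminus\{0\}$, then
\[|A|\le2N^n(\log N)^{-c}.\]
\end{theorem}

For example, take the $M_i$ to be multiplications by Gaussian integers. Then a subset of $[N]^2$ with no similar copy of a given finite set $S\subseteq\Z^2$ has density $O((\log N)^{-c_S})$. The qualitative form of Theorem~\ref{thm:matrix} follows from \cite{FK78}. Logarithmic savings were known for three points (see Pilatte \cite{Pil22}), and Prendiville \cite{Pre15} saved a power of $\log\log N$ for four.

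For ordinary progressions the proof gives an explicit exponent.

\begin{theorem}\label{thm:uniform}
There is an absolute constant $C$ such that $r_k(N)\le2N(\log N)^{-2^{-Ck}}$ for all $k\ge3$ and $N\ge2$.
\end{theorem}

For fixed $k$ and large $N$, Theorem~\ref{thm:uniform} is weaker than \eqref{eq:oai}, which we neither use nor improve. It should be compared with \eqref{eq:gowers}, since the dependence on $k$ in \eqref{eq:lss} and \eqref{eq:oai} is unspecified. The advances for fixed $k$ are Theorem~\ref{thm:main} with $\ell\ge2$ and Theorem~\ref{thm:matrix} with $n\ge2$. One would expect bounds of the shape \eqref{eq:oai} in these cases too, but our method stops at a power of $\log N$.

\subsection{Proof outline and techniques}
\subsubsection{Local constancy at polynomial cost}
The obstructions to Gowers uniformity are the dual functions
\[\phi(x)=\E_h\,w(h)\prod_{\omega\in\{0,1\}^s\setminus\{0\}}g_\omega(x+\omega\cdot h).\]
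We show that $\phi$ is within $\eta$, in $L^2$, of a function that is constant on each part of a partition into progressions of length at least $N^{\eta^{O_{s,\ell}(1)}}$. The nilsequence approach of \cite{LSS24} gives an exponent quasipolynomial in $\eta$, and polynomial dependence is essential for us. As in \cite{Pre17}, all common differences are $\ell$th powers, so the problem is preserved on passing to a part.

\subsubsection{Linearizing the large spectrum}
We follow the plan of Gowers \cite{Gow01} and show that the large Fourier coefficients of an iterated derivative occur at frequencies that are locally multiaffine in the shifts. From that paper we also take the use of additive quadruples and the device of recovering an affine function from two sampled rows. Our induction, however, runs over the functions that have bounded Fourier $\ell^1$-norm in each variable separately. This class is closed under fixing a variable. We show that the Bohr set on which the spectrum becomes affine can be read off from the spectra of a few such restrictions. Long lists of functions are treated at once, as in \cite{GT09,LSS24}.

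\subsubsection{Dense models at every scale}
As in \cite{Hea87,Sze90}, we accept a larger loss of length in exchange for a larger increment: a gain of a factor $K$ in density may cost a factor $K^\beta$ in $\log N$. If no such increment exists, then for every $K$ the normalized indicator function of $A$ has a model bounded by $K$, with error a large negative power of $K$. Dense models originate in \cite{GT08}, and we construct them by duality as in \cite{Gow10,RTTV08}. The counts for consecutive models differ by a summable amount. The first model is almost constant and the last is the indicator function itself, so $A$ contains the required pattern.

\subsection{Organization and notation}
Section~\ref{sec:schmidt} partitions boxes so that given polynomials become almost constant. Section~\ref{sec:spectrum} linearizes large spectra, Section~\ref{sec:dual} treats dual functions, and Section~\ref{sec:proof} proves the three theorems.

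Implied constants are absolute unless subscripts indicate otherwise. Densities, inner products and $L^2$-norms refer to uniform probability measures. For a partition $\mc P$, the operator $\Pi_{\mc P}$ averages over parts. We put $e(\alpha)=e^{2\pi i\alpha}$ and $e_p(a)=e(a/p)$ for a prime $p$, and identify $\F_p$ with $[p]$. For a function $g$ on $\F_p^n$ let
\[\widehat g(\xi)=\E_xg(x)e_p(-\xi\cdot x),\qquad\snorm g_A=\sum_\xi|\widehat g(\xi)|,\qquad\Spec_\eta(g)=\{\xi:|\widehat g(\xi)|\ge\eta\}.\]

The integer $\ell\ge1$ is fixed throughout. A \emph{box} $Q\subseteq\Z^n$ is a product of $n$ arithmetic progressions, its \emph{sides}, which have the same common difference. We require this \emph{step} to be a positive $\ell$th power. The \emph{width} $\wid(Q)$ is the least cardinality of a side, and $Q$ is \emph{balanced} if no side has more than $2\wid(Q)$ elements. Cutting the sides partitions any box into balanced boxes without decreasing the width. A \emph{standard box} is a balanced box $[N_1]\times\cdots\times[N_n]$. Every balanced box is the image of a standard one under a map $x\mapsto x_0+t^\ell x$, and these maps send boxes to boxes.

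A partition of $Q$ has \emph{cost $D$} if its parts are boxes of width at least $\wid(Q)^{1/D}$. Whenever we construct a partition of cost $D\ge1$, the only size assumption will be $\wid(Q)\ge e^D$. Constructions of costs $D_1,\ldots,D_m$ can therefore be applied in succession to any box of width at least $\exp(D_1\cdots D_m)$, and the result has cost $D_1\cdots D_m$.

\section{Schmidt's problem on boxes}\label{sec:schmidt}
The goal of this section is the following lemma. Its bound does not depend on the ambient dimension.

\begin{lemma}\label{lem:poly}
Let $r,d\ge1$ and $\eps\in(0,1/2]$. Let $P_1,\ldots,P_d$ be real polynomials on $\Z^n$, each of degree at most $r$ and each involving at most $r$ variables. With $D=(d/\eps)^{O(\ell r^2)}$, every box of width at least $e^D$ has a partition of cost $D$ such that $\tnorm{P_i(v)-P_i(v')}\le\eps$ for all $i$ whenever $v,v'$ lie in the same part.
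\end{lemma}

We deduce this from a theorem of Schmidt \cite{Sch77}.

\begin{prop}\label{prop:schmidt}
Let $j,d\ge1$ and $L\ge2$ be integers and let $\alpha\in\R^d$. There is a positive integer $q\le(dL)^{2^{O(j)}d^2}$ with $\tnorm{q^j\alpha_i}\le1/L$ for all $i$.
\end{prop}

Theorem~\ref{thm:uniform} needs the dependence on $j$, so we include a proof, along the lines of \cite[Appendix~A]{GT09}. We begin with Weyl's inequality.

\begin{lemma}\label{lem:weyl}
Let $P(m)=\alpha m^j+\cdots$ be a real polynomial of degree at most $j$, where $j\ge1$. Suppose that $|\sum_{m\in I}e(P(m))|\ge N/U$ for some interval $I\subseteq[N]$ and some $U\ge2$. Then $\tnorm{q\alpha}\le TN^{-j}$ for some $1\le q\le T$, where $T=U^{C^j}$ and $C$ is absolute.
\end{lemma}
\begin{proof}
We use Vinogradov's lemma \cite[Lemma~3.2]{GT12}: if $0<4\eps\le\delta<1/2$ and $\tnorm{\theta h}\le\eps$ for at least $\delta N$ values $h\in[N]$, then $\tnorm{q'\theta}\le\delta^{-O(1)}\eps/N$ for some $1\le q'\le\delta^{-O(1)}$.

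For $j=1$, sum the geometric series. Let $j\ge2$. The conclusion is trivial if $N^j\le T$, so we may assume that $N\ge2U^2$. Squaring the sum shows that, for at least $N/(8U^2)$ values $h\in[N]$, the sum of $e(P(m+h)-P(m))$ over an interval has modulus at least $N/(8U^2)$. Put $T'=(8U^2)^{C^{j-1}}$. By induction and pigeonholing, there is $q\le T'$ such that $\tnorm{qj\alpha h}\le T'N^{1-j}$ for at least $N/T'^2$ values of $h$. If $N^{j-1}\le4T'^3$, then $N^j\le16T'^6\le T$. Otherwise Vinogradov's lemma gives $q'\le T'^{O(1)}$ with $\tnorm{q'qj\alpha}\le T'^{O(1)}N^{-j}$. Since $j\le T'$, this suffices when $C$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:schmidt}]
Put $B=100d^2L^2$ and $U=B^{2d}$, so that $4^dUe^{-\pi B/2}\le1/4$. For a suitable integer $T=U^{2^{O(j)}}$ we prove the following by induction on $m$. If $\Lambda\subseteq\Z^d$ is a lattice of rank $m$ and covolume $\Delta\le B^{2d-m}$, and $v$ is in its real span, then
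\[\dist(q^jv,\Lambda)\le\sqrt B+m\qquad\text{for some }q\in[T^m].\]
The proposition follows on taking $\Lambda=B\Z^d$ and $v=B\alpha$.

The case $m=0$ is trivial. Let $m\ge1$ and $N=T^m$, and suppose that $\dist(q^jv,\Lambda)>\sqrt B$ for all $q\in[N]$. We have $\sum_{\lambda\in\Z^d}e^{-\pi|x-\lambda|^2/2}\le2^d$ for every $x\in\R^d$. Poisson summation in the span of $\Lambda$ therefore gives
\[\sum_{\xi\in\Lambda^*}e^{-\pi|\xi|^2}\E_{q\in[N]}e(q^j\xi\cdot v)=\Delta\,\E_{q\in[N]}\sum_{\lambda\in\Lambda}e^{-\pi|q^jv-\lambda|^2}\le\frac14,\]
and also $\sum_{\xi\in\Lambda^*}e^{-\pi|\xi|^2/2}\le4^dU$. In the displayed sum, $\xi=0$ contributes $1$, and the terms with $|\xi|>\sqrt B$ contribute at most $1/4$ in modulus. Hence some $\xi$ with $0<|\xi|\le\sqrt B$ has $|\E_qe(q^j\xi\cdot v)|\ge U^{-2}$.

Write $\xi=a\xi_0$ with $\xi_0\in\Lambda^*$ primitive and $a\ge1$. The lattice $\Lambda'=\Lambda\cap\xi_0^\perp$ has covolume $\Delta|\xi_0|\le B^{2d-m+1}$. This covolume is at least $1$, as $\Lambda'\subseteq\Z^d$. Thus $|\xi_0|\ge1/U$ and $a\le U^2$. By Lemma~\ref{lem:weyl}, there is an integer $T_0=U^{2^{O(j)}}$ such that $\tnorm{q_0\xi_0\cdot v}\le T_0N^{-j}$ for some $q_0\in[T_0]$. Since $\xi_0\cdot\Lambda=\Z$, we can write
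\[q_0v=\lambda+v'+v'',\qquad\lambda\in\Lambda,\quad v'\in\operatorname{span}\Lambda',\quad|v''|\le UT_0N^{-j}.\]
Take $T=UT_0$. The inductive hypothesis for $\Lambda'$ and $q_0^{j-1}v'$ supplies $q_1\le N/T$. Then $q=q_0q_1$ is as required, because $q_1^jq_0^{j-1}|v''|\le U(T_0/T)^j\le1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
Let $D_0=2^{C\ell r}d^3/\eps$ with $C$ large. Suppose that the $P_i$ have degree at most $j$, where $1\le j\le r$, and that the box has width $W\ge e^{D_0}$. We find a partition of cost $D_0$ such that, on each part, $P_i$ is within $\eps/(2r)$ modulo $1$ of a polynomial of degree at most $j-1$ in the same variables. Repeating this $r$ times proves the lemma with $D=D_0^r$.

Rescale the box to have step $1$, and put $L=\lceil W^{1/D_0}\rceil\le W^{2/D_0}$. There are at most $4^rd$ coefficients $\alpha$ of monomials of degree $j$. Proposition~\ref{prop:schmidt}, with exponent $j\ell$, gives $q$ such that all of them satisfy
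\[\tnorm{q^{j\ell}\alpha}\le\frac{\eps}{2r(8L)^r},\qquad\text{and}\qquad q^\ell L\le L^{2^{O(\ell r)}d^3/\eps}\le W.\]
Split every side into progressions of step $q^\ell$ and length between $L$ and $2L$. The points of a resulting box are $v_0+q^\ell u$ with $0\le u_i<2L$. As a polynomial in $u$, the degree $j$ part of $P_i(v_0+q^\ell u)$ has at most $4^r$ terms, with coefficients $q^{j\ell}\alpha$. It is therefore within $\eps/(2r)$ of an integer.
\end{proof}

\section{Linearizing the large spectrum}\label{sec:spectrum}
Fix a prime $p$. Let $\mc A_r$ be the class of functions $\kappa\colon\F_p^r\to\mathbb C$ whose restriction to every axis-parallel line has $A$-norm at most $1$. Such functions are bounded by $1$, and fixing a variable maps $\mc A_r$ into $\mc A_{r-1}$.

A \emph{frequency map of arity $r$} assigns a set $\Gamma(h)\subseteq\F_p$ to each $h\in\F_p^r$. From now on, a \emph{line} is the graph of an affine map $\F_p\to\F_p$. For $\Theta\subseteq\F_p$, an integer progression $I\subseteq[p]$ is \emph{$(\Theta,R)$-short} if $\tnorm{\theta(y-y')/p}\le1/R$ for all $\theta\in\Theta$ and $y,y'\in I$.

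\begin{definition}\label{def:tame}
A frequency map $\Gamma$ of arity $0$ is \emph{$R$-tame} if its value has at most $R$ elements. For arity $r\ge1$, write the argument as $(h,y)\in\F_p^{r-1}\times\F_p$. Then $\Gamma$ is \emph{$R$-tame} if both of the following hold.
\begin{itemize}
\item[(a)] For each $y$, the map $\Gamma(\cdot,y)$ is $R$-tame.
\item[(b)] There is an $R$-tame map $\Theta$ of arity $r-1$ such that, for each $h$ and each $(\Theta(h),R)$-short progression $I$, the set $\{(y,\xi):y\in I,\ \xi\in\Gamma(h,y)\}$ is covered by at most $R$ lines.
\end{itemize}
\end{definition}

By induction on $r$, tameness is preserved on increasing $R$ or shrinking the sets $\Gamma(h)$, and a pointwise union of $m$ maps that are $R$-tame is $mR$-tame. The two results of this section say that large spectra are tame, and that tame maps are locally multiaffine. Here \emph{multiaffine} means of degree at most one in each variable.

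\begin{prop}\label{prop:tame}
Let $r\ge0$, $\kappa\in\mc A_{r+1}$ and $\eta\in(0,1/2]$. There is an $\eta^{-C^{r+1}}$-tame map $\Gamma$ of arity $r$ such that $\Gamma(h)=\Spec_\eta(\kappa(h,\cdot))$ outside a set of $h\in\F_p^r$ of density at most $\eta$. The constant $C$ is absolute.
\end{prop}

\begin{prop}\label{prop:cover}
Let $r\ge0$ and $B\ge2$ be integers, and let $\Gamma_1,\ldots,\Gamma_m$ be $B$-tame maps of arity $r$, with $m\le B$. For each $i$ let $\pi_i\colon\Z^n\to\Z^r$ select $r$ distinct coordinates. With $D=B^{\ell2^{O(r)}}$, every box $Q\subseteq[p]^n$ of width at least $e^D$ has a partition of cost $D$ and a subset $E$ of density at most $1/B$ with the following property. For each part $Q'$ and each $i$ there is a list $\mc L$ of at most $B^{34^r}$ multiaffine maps $\F_p^r\to\F_p$ such that
\[\Gamma_i(\pi_iv)\subseteq\{\lambda(\pi_iv):\lambda\in\mc L\}\qquad\text{for all }v\in Q'\setminus E.\]
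\end{prop}

We use two standard facts about a finite set $G$ in an abelian group; see \cite{TV06}. Let $K\ge2$. The Balog--Szemer\'edi--Gowers theorem states that if $G$ has at least $|G|^3/K$ additive quadruples, then some $G'\subseteq G$ has $|G'|\ge K^{-O(1)}|G|$ and $|G'-G'|\le K^{O(1)}|G'|$. The Pl\"unnecke--Ruzsa inequality gives $|G+G+G-G|\le K^4|G|$ whenever $|G-G|\le K|G|$.

The first lemma concerns a function $\theta$ whose graph has small doubling. It shows that a few random tests suffice to make $x\mapsto e_p(\theta(x)t)$ close to a character, simultaneously for all $t$ that pass them.

\begin{lemma}\label{lem:sample}
For $\eps\in(0,1/2]$ there is a random set $Z\subseteq\F_p$ of size at most $\eps^{-O(1)}$, whose law depends only on $p$ and $\eps$, with the following property. Let $G$ be the graph of a function $\theta\colon S\to\F_p$, where $S\subseteq\F_p$, $|S|\ge\eps p$ and $|G-G|\le|G|/\eps$. With probability at least $1-\eps$, for every $t$ satisfying $\tnorm{\theta(x)t/p}\le\eps$ for all $x\in S\cap Z$ there is $z\in\F_p$ such that
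\[\E_{x\in\F_p}1_S(x)|e_p(\theta(x)t)-e_p(zx)|^2\le(20\eps)^2.\]
\end{lemma}
\begin{proof}
Let $m_1=\lceil4\eps^{-4}\rceil$ and $m_2=\lceil2m_1^2\eps^{-7}\rceil$. Independently and uniformly choose points $u_1,\ldots,u_{m_1}\in\F_p$ and $m_2$ \emph{test pairs} in $\F_p^2$. Let $Z$ be the set of differences of all $m_1+2m_2$ chosen elements.

Put $U=\bigcup_a(u_a+S)$. For $v\in U$ let $a(v)$ be the least $a$ with $v-u_a\in S$, and set $\varphi(v)=\theta(v-u_{a(v)})$. Set $\varphi=0$ off $U$. An \emph{edge} is a pair $(v,v')\in U^2$ with $v'-v\in S$, and its \emph{defect} is
\[\zeta=\varphi(v)+\theta(v'-v)-\varphi(v').\]
Then $(u_{a(v')}-u_{a(v)},\zeta)\in G+G-G$. Translates of $G$ by distinct points with the same first coordinate are disjoint. By the Pl\"unnecke--Ruzsa inequality, at most $\eps^{-4}$ points of $G+G-G$ therefore have any given first coordinate. So there are at most $m_1^2\eps^{-4}$ different defects.

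Call an edge \emph{good} if some test pair is an edge with the same defect. Given the $u_a$, a defect that occurs on a set of density $\rho$ in $\F_p^2$ is missed with probability $(1-\rho)^{m_2}$, and $\rho(1-\rho)^{m_2}\le1/m_2$. The pairs with $v'-v\in S$ that are not good edges thus have expected density at most
\[2(1-\eps)^{m_1}+m_1^2\eps^{-4}/m_2\le\eps^3.\]
With probability at least $1-\eps$ their density is at most $\eps^2$. Assume that this holds.

Let $t$ be as in the statement and put $\Phi(v)=e_p(\varphi(v)t)$. The defect of a good edge has the form $\theta(x_1)+\theta(x_2)-\theta(x_3)$ with $x_i\in S\cap Z$, so it satisfies $\tnorm{\zeta t/p}\le3\eps$. By Parseval's identity,
\begin{align*}
\sum_z|\widehat\Phi(z)|^2\,\E_x1_S(x)|e_p(zx)-e_p(\theta(x)t)|^2
&=\E_{x,v}1_S(x)|\Phi(v+x)-e_p(\theta(x)t)\Phi(v)|^2\\
&\le(6\pi\eps)^2+4\eps^2\le(20\eps)^2.
\end{align*}
Since $\sum_z|\widehat\Phi(z)|^2=1$, some $z$ has the required property.
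\end{proof}

We can now use the spectrum in one variable to linearize the spectrum in another.

\begin{lemma}\label{lem:two}
For $\eta\in(0,1/2]$ there are $R=\eta^{-O(1)}$ and a random set $Z\subseteq\F_p$ of size at most $R$, whose law depends only on $p$ and $\eta$, with the following property. Let $\kappa\in\mc A_2$ and put
\[\Theta=\bigcup_{x\in Z}\Spec_{1/R}(\kappa(\cdot,x)).\]
With probability at least $1-\eta$ there is $Y\subseteq\F_p$ of density at most $\eta$ such that, for every $(\Theta,R)$-short progression $I$, at most $R$ lines cover
\[\{(y,\xi):y\in I\setminus Y,\ \xi\in\Spec_\eta(\kappa(y,\cdot))\}.\]
\end{lemma}
\begin{proof}
\noindent\textbf{Step 1: Decomposition into graphs.}
Write $\kappa(y,x)=\sum_\theta c(x,\theta)e_p(\theta y)$ and let $\tau=\eta^3/32$. The set $\Delta=\{(x,\theta):|c(x,\theta)|\ge\tau\}$ has at most $p/\tau$ elements.

Suppose that $G\subseteq\Delta$ is the graph of $\theta\colon S\to\F_p$ with $|S|\ge\tau p$. Put $u_y(x)=1_S(x)\epsilon(x)e_p(-\theta(x)y)$, where $|\epsilon(x)|=1$ and $\epsilon(x)c(x,\theta(x))>0$. Since $\snorm{\kappa(y,\cdot)}_A\le1$,
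\[\tau^2\le\E_{x,y}\kappa(y,x)u_y(x)\le\E_y\max_\xi|\widehat{u_y}(\xi)|\le\Big(\E_y\sum_\xi|\widehat{u_y}(\xi)|^4\Big)^{1/4}.\]
Expanding the last expression shows that $G$ has at least $\tau^8p^3$ additive quadruples. By the Balog--Szemer\'edi--Gowers theorem, it contains $G'$ with $|G'|\ge\sigma p$ and $|G'-G'|\le|G'|/\sigma$, where $\sigma=\tau^{O(1)}$.

Remove such sets from $\Delta$ until the remaining points have fewer than $\tau p$ first coordinates. We obtain disjoint graphs of functions $\theta_j\colon S_j\to\F_p$ for $1\le j\le m$, where $m\le1/(\sigma\tau)$. Put
\[\kappa_j(y,x)=1_{S_j}(x)c(x,\theta_j(x))e_p(\theta_j(x)y).\]
Parseval's identity in $y$ gives $\snorm{\kappa-\sum_j\kappa_j}_2^2\le2\tau$. Hence, for $y$ outside a set $Y$ of density at most $\eta$,
\begin{equation}\label{eq:row}
\Big\|\kappa(y,\cdot)-\sum_j\kappa_j(y,\cdot)\Big\|_2\le\eta/4.
\end{equation}

\noindent\textbf{Step 2: Linearization.}
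Take $Z$ from Lemma~\ref{lem:sample} with $\eps=\eta\tau\sigma^2/200$. With probability at least $1-m\eps\ge1-\eta$, its conclusion holds for all $m$ graphs. Choose $R=\eta^{-O(1)}$ to exceed $1/\eps$, $4/(\sigma^3\tau^3\eta^2)$ and the bound for $|Z|$. We may assume that $p>R$, since $p$ lines cover $\F_p^2$.

Let $I=\{y_0+qt:0\le q<|I|\}$ be $(\Theta,R)$-short, with $1\le t<p$. We have $\theta_j(x)\in\Theta$ for $x\in S_j\cap Z$. So for $0\le q<|I|$ there are $z_{j,q}$, with $z_{j,0}=0$, such that
\begin{equation}\label{eq:char}
\E_x1_{S_j}(x)|e_p(\theta_j(x)qt)-e_p(z_{j,q}x)|^2\le(20\eps)^2.
\end{equation}
By the triangle inequality, $z=z_{j,q+1}-z_{j,q}-z_{j,1}$ satisfies
\[\E_x1_{S_j}(x)|e_p(zx)-1|^2\le(60\eps)^2<\sigma^3/8.\]
If $z\ne0$, then at most $\sigma p/4+1\le\sigma p/2$ values of $x$ have $\tnorm{zx/p}\le\sigma/8$. All other $x$ have $|e_p(zx)-1|\ge\sigma/2$, which contradicts this bound. Thus $z=0$, and so $z_{j,q}=qz_j$ for some $z_j$.

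If $y_0+qt\in I\setminus Y$, then by \eqref{eq:row} and \eqref{eq:char} the function $\kappa(y_0+qt,x)$ is within $\eta/4+20m\eps\le\eta/2$ in $L^2$ of $\sum_j\kappa_j(y_0,x)e_p(qz_jx)$. Therefore
\[\Spec_\eta(\kappa(y_0+qt,\cdot))\subseteq\bigcup_j\big(\Spec_{\eta/(2m)}(\kappa_j(y_0,\cdot))+qz_j\big).\]
By Parseval's identity, this gives a cover by at most $4m^3/\eta^2\le R$ lines.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tame}]
For $r=0$ the spectrum has at most $1/\eta$ elements. Let $r\ge1$ and write $\kappa=\kappa(h,y,x)$ with $h\in\F_p^{r-1}$. Apply Lemma~\ref{lem:two}, with parameter $\eta/4$ and a common random set $Z$, to all the functions $\kappa(h,\cdot,\cdot)$. Let $R_0$ be its bound. Fix $Z$ so that the conclusion fails only for $h$ in a set $E_0$ of density at most $\eta/4$. For the other $h$, let $Y_h$ be the exceptional set in that lemma.

Put $\eta'=\eta/(4R_0)$. For each $x\in Z$, apply the inductive hypothesis with parameter $\eta'$ to $\kappa(\cdot,\cdot,x)$, obtaining a tame map $\Theta_x$ and an exceptional set $E_x'$. For each $y$, apply it with parameter $\eta/4$ to $\kappa(\cdot,y,\cdot)$, obtaining an exceptional set $E_y''$. Set $\Gamma(h,y)=\emptyset$ if
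\[h\in E_0\cup E_y''\cup\bigcup_{x\in Z}E_x'\qquad\text{or}\qquad y\in Y_h,\]
and $\Gamma(h,y)=\Spec_\eta(\kappa(h,y,\cdot))$ otherwise. The excluded pairs have density at most $\eta$. Condition (a) holds by the choice of $E_y''$, and (b) holds with $\Theta=\bigcup_{x\in Z}\Theta_x$. The tameness parameter is at most $R_0\eta'^{-C^r}$, which is at most $\eta^{-C^{r+1}}$ when $C$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
For $r=0$ use the trivial partition and constant maps. Let $r\ge1$ and write $\pi_iv=(h_i,y_i)$.

\noindent\textbf{Step 1: The last variable.}
Apply the inductive hypothesis, with parameter $3B$, to the maps $\Theta_i$ from Definition~\ref{def:tame}(b). This gives an exceptional set $E_1$ of density at most $1/(3B)$. On each part apply Lemma~\ref{lem:poly}, with $\eps=1/B$, to the polynomials $\lambda(h_i)y_i/p$. Here $\lambda$ runs over the list for $\Theta_i$, with its coefficients lifted to $\Z$.

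Let $Q_1$ be a resulting box, and let $I_i$ be its side in the coordinate $y_i$. Call $h$ \emph{good for $i$} if $B$ lines cover $\{(y,\xi):y\in I_i,\ \xi\in\Gamma_i(h,y)\}$, and fix such a cover for each good $h$. If $v\in Q_1\setminus E_1$, then $I_i$ is $(\Theta_i(h_i),B)$-short, so $h_i$ is good for $i$.

\noindent\textbf{Step 2: Sampling rows.}
For each $i$, choose $b=18B^3$ independent uniform elements of $I_i$. Our choice of $D$ will ensure that $|I_i|\ge b$. For a good $h$ and an affine map $\nu$ from its cover, let
\[T_{h,\nu}=\{y\in I_i:\nu(y)\in\Gamma_i(h,y)\},\]
and let $\rho$ be its density in $I_i$. Say that $T_{h,\nu}$ is \emph{missed} if it contains fewer than two distinct sampled elements. If $|T_{h,\nu}|\le1$, then $\rho\le1/b$. Otherwise $T_{h,\nu}$ splits into two sets of density at least $\rho/3$, so it is missed with probability at most $2e^{-\rho b/3}$. In either case, $\rho$ times this probability is at most $6/b$.

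Let $E_2$ consist of the $v\in Q_1$ for which, for some $i$, the point $h_i$ is good and $y_i$ lies in a missed set $T_{h_i,\nu}$. Its expected density is at most $6B^2/b=1/(3B)$. Fix samples for which this bound holds.

\noindent\textbf{Step 3: The other variables.}
Apply the inductive hypothesis on $Q_1$, with parameter $Bb\le B^9$, to the maps $\Gamma_i(\cdot,y)$ for all sampled $y$. This gives an exceptional set $E_3$ of density at most $1/(3B)$. Suppose that $v$ lies outside the three exceptional sets and that $\xi\in\Gamma_i(h_i,y_i)$. Then $\xi=\nu(y_i)$ for some $\nu$ such that $T_{h_i,\nu}$ contains two distinct sampled elements $y',y''$. We have $\nu(y')=\lambda'(h_i)$ and $\nu(y'')=\lambda''(h_i)$ for maps $\lambda',\lambda''$ in the new lists. Thus
\[\xi=\frac{(y_i-y'')\lambda'(h_i)-(y_i-y')\lambda''(h_i)}{y'-y''}\]
in $\F_p$. These expressions are multiaffine, and their number is at most $(bB^{9\cdot34^{r-1}})^2\le B^{34^r}$.

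It remains to bound the cost, which we write as $B^{\gamma_r}$. The two inductive calls cost at most $B^{3\gamma_{r-1}}$ and $B^{9\gamma_{r-1}}$. Lemma~\ref{lem:poly} costs $B^{O(\ell r^234^r)}$. We include an extra factor $b$ in $D$ to ensure that $|I_i|\ge b$. Hence we can take $\gamma_r=12\gamma_{r-1}+O(\ell r^234^r)$, which gives $\gamma_r\le\ell2^{O(r)}$.
\end{proof}

\section{Local constancy of dual functions}\label{sec:dual}
In this section we show that a list of dual functions can be made almost constant on the parts of a single partition.

\begin{definition}\label{def:dual}
Let $X\subseteq\Z^n$ be a standard box of width $N$. A \emph{dual function of order $s$} on $X$ is a function
\[\phi(x)=\E_{h\in H}\,w(h)\prod_{\omega\in\{0,1\}^s\setminus\{0\}}g_\omega(x+\omega_1h_1+\cdots+\omega_sh_s).\]
Here $H\subseteq(\Z^n)^s$ is a product of $ns$ intervals, each with between $N/2$ and $4N$ elements, and $w\colon H\to[-1,1]$ and $g_\omega\colon\Z^n\to[-1,1]$ are arbitrary. A dual function of order $0$ is a constant in $[-1,1]$.
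\end{definition}

\begin{theorem}\label{thm:dual}
There is $1\le\beta_0\le\ell2^{O(ns)}$ with the following property. Let $B\ge2$ be an integer, let $D=B^{\beta_0}$, and let $\phi_1,\ldots,\phi_B$ be dual functions of order $s$ on a standard box $X\subseteq\Z^n$. Every partition $\mc P$ of $X$ into boxes of width at least $M\ge e^D$ has a refinement $\mc P'$ into balanced boxes of width at least $M^{1/D}$ such that
\[\snorm{\phi_i-\Pi_{\mc P'}\phi_i}_2\le1/B\qquad\text{for all }i.\]
\end{theorem}
\begin{proof}
We use induction on $s$, the case $s=0$ being trivial. Let $s\ge1$ and $N=\wid(X)$. Choose a prime $p$ with $(4s+2)N\le p\le12sN$, and put
\[V=(24s)^{ns},\qquad\eta=(40VB^2)^{-2},\qquad T=16B^4,\qquad r=n(s-1).\]

\noindent\textbf{Step 1: Fourier expansion in the last shift.}
Consider one of the dual functions $\phi$. By translating $w$ and the $g_\omega$, we may assume that the intervals forming $H$ begin at $1$. All arguments of the $g_\omega$ then lie in $[p]^n$, so we may regard the $g_\omega$ as functions on $\F_p^n$. Extend $w$ by zero. Write $H=H'\times J$, where $J\subseteq\Z^n$ is the range of the last shift. The sets $J$ and $X\times H'$ have density at least $1/V$ in $\F_p^n$ and $\F_p^{n+r}$ respectively. For $h\in\F_p^r$, with $\omega$ ranging over $\{0,1\}^{s-1}$, define
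\begin{gather*}
G_h(x)=\prod_{\omega\ne0}g_{(\omega,0)}(x+\omega\cdot h),\qquad a_h(x)=\prod_\omega g_{(\omega,1)}(x+\omega\cdot h),\\
\psi_h(x)=\E_{y\in J}w(h,y)a_h(x+y).
\end{gather*}
Then $\phi=\E_{h\in H'}G_h\psi_h$ on $X$. Also $\widehat{\psi_h}(\xi)=\widehat{a_h}(\xi)b_h(\xi)$, where $b_h(\xi)=\E_{y\in J}w(h,y)e_p(\xi\cdot y)$ satisfies $\sum_\xi|b_h(\xi)|^2\le V$. In particular $\snorm{\psi_h}_A\le\sqrt V$.

Let $\mathbf e_1,\ldots,\mathbf e_n$ be the coordinate vectors. For $y\in\F_p$ put
\[\kappa_j(h,y)=\E_{x\in\F_p^n}a_h(x)a_h(x+y\mathbf e_j)=\sum_\xi|\widehat{a_h}(\xi)|^2e_p(\xi_jy).\]
As a function of any one of its $r+1$ scalar variables $u$, this has the form $\E_xf(x)f'(x+u\mathbf e)$, where $|f|,|f'|\le1$ and $\mathbf e$ is a coordinate vector. By Cauchy--Schwarz and Parseval, $\kappa_j\in\mc A_{r+1}$. Let $\Gamma_j$ be the map given by Proposition~\ref{prop:tame} with parameter $\eta$. Let $\wt\psi_h$ be the part of the Fourier expansion of $\psi_h$ with frequencies in $\prod_j\Gamma_j(h)$.

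For $h$ outside a set of density $n\eta$, this product contains every $\xi$ with $|\widehat{a_h}(\xi)|^2\ge\eta$, and so $\snorm{\psi_h-\wt\psi_h}_2^2\le\eta V$ on $\F_p^n$. For all $h$ the same quantity is at most $1$. Consequently
\begin{equation}\label{eq:trunc}
\E_{x\in X,\,h\in H'}|\psi_h(x)-\wt\psi_h(x)|^2\le2\eta V^2.
\end{equation}

\noindent\textbf{Step 2: A common partition.}
Let $H_i'$ be the set $H'$ belonging to $\phi_i$, and form the box
\[\Omega=X\times\prod_{i=1}^B(H_i')^T,\]
with points $(x,\mathbf h)$, where $\mathbf h=(h_{i,a})_{i\le B,\,a\le T}$. Write $\psi_{i,a}$, $\wt\psi_{i,a}$ and $G_{i,a}$ for the functions on $\Omega$ obtained by evaluating those attached to $\phi_i$ at $x$ and $h_{i,a}$.

A part of $\mc P$ has step at most $4N/M$. Splitting the other sides of $\Omega$ into residue classes modulo this step gives a partition of $\Omega$ into boxes of width at least $\lfloor M/8\rfloor\ge\sqrt M$. On each of these, apply Proposition~\ref{prop:cover} to the $nBT$ maps $\Gamma_j(h_{i,a})$. Take its parameter to exceed $nBT$, $1/\eta$ and the tameness parameter; it can be chosen of size $B^{2^{O(ns)}}$. On each new part apply Lemma~\ref{lem:poly}, with $\eps=\eta$, to the polynomials $\lambda(h_{i,a})x_j/p$, where $\lambda$ runs over the list for $\Gamma_j(h_{i,a})$. Finally, cut the parts into balanced boxes. We obtain a partition $\mc Q$ of $\Omega$ into boxes of width at least $M^{1/D_1}$, where $D_1=B^{\ell2^{O(ns)}}$.

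Let $\Pi_x$ average over $x$ within each box of $\mc Q$, keeping $\mathbf h$ fixed. Define $\Pi_{\mathbf h}$ with the roles reversed. Both are orthogonal projections on $L^2(\Omega)$.

For $(x,\mathbf h)$ outside a set of density $\eta$, every frequency $\xi$ of $\wt\psi_{i,a}(\cdot,\mathbf h)$ satisfies $\tnorm{\xi\cdot(x-x')/p}\le n\eta$ for all $(x',\mathbf h)$ in the same box. Since $\snorm{\wt\psi_h}_A\le\sqrt V$ and $n\le\sqrt V$, this and \eqref{eq:trunc} give
\begin{equation}\label{eq:flat}
\snorm{\psi_{i,a}-\Pi_x\psi_{i,a}}_2\le V\sqrt{2\eta}+2\pi n\eta\sqrt V+2\sqrt{\eta V}\le10V\sqrt\eta=\frac1{4B^2}.
\end{equation}

\noindent\textbf{Step 3: Lowering the order.}
For fixed $x$, the quantity $\E_{a\le T}G_{i,a}\psi_{i,a}$ is an average of $T$ independent variables, each bounded by $1$ and with mean $\phi_i(x)$. It is therefore within $T^{-1/2}=1/(4B^2)$ of $\phi_i$ in $L^2(\Omega)$. Define
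\[F_i=\E_{a\le T}\Pi_{\mathbf h}\big(G_{i,a}\,\Pi_x\psi_{i,a}\big).\]
As $\Pi_{\mathbf h}\phi_i=\phi_i$, it follows from \eqref{eq:flat} that $\snorm{\phi_i-F_i}_2\le1/(2B^2)$. Summing the squares over $i$, we find one $\mathbf h$ for which
\[\snorm{\phi_i-F_i(\cdot,\mathbf h)}_{L^2(X)}\le1/(2B)\qquad\text{for all }i.\]

The boxes of $\mc Q$ meeting $X\times\{\mathbf h\}$ induce a partition of $X$ that refines $\mc P$. Let $P\times\prod_{i,a}H_{i,a}$ be one of these boxes. On it, $\Pi_x\psi_{i,a}$ is a function $w_{i,a}(h_{i,a})$ with values in $[-1,1]$. So for $x\in P$,
\[F_i(x,\mathbf h)=\E_{a\le T}\,\E_{h\in H_{i,a}}w_{i,a}(h)G_h(x),\]
where $G_h$ belongs to $\phi_i$. All sides of the box have the same step, and their lengths are within a factor of two. After rescaling $P$, each inner average is thus a dual function of order $s-1$. Apply the inductive hypothesis to these $BT\le B^9$ functions, starting from the trivial partition of $P$. The resulting partition $\mc P'$ of $X$ has the property that each $\phi_i$ is within $1/(2B)+1/(BT)\le1/B$ of a function constant on its parts.

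The exponent satisfies $\beta_0(s)\le9\beta_0(s-1)+\ell2^{O(ns)}$, so $\beta_0(s)\le\ell2^{O(ns)}$.
\end{proof}

\begin{corollary}\label{cor:dual}
Let $\phi$ lie in the convex hull of the dual functions of order $s$ on $X$. Let $\eta\in(0,1/2]$ and $D=\eta^{-5\beta_0}$. Every partition of $X$ into boxes of width at least $M\ge e^D$ has a refinement $\mc P'$ into balanced boxes of width at least $M^{1/D}$ such that $\snorm{\phi-\Pi_{\mc P'}\phi}_2\le\eta$.
\end{corollary}
\begin{proof}
Let $B=\lceil4\eta^{-2}\rceil\le\eta^{-5}$. By random sampling, $\phi$ is within $\eta/2$ in $L^2$ of an average of $B$ dual functions. Apply Theorem~\ref{thm:dual} to them.
\end{proof}

\section{Completing the proof}\label{sec:proof}
We first isolate the properties of a pattern that the density increment uses and check them in our two cases. We then run the increment.

\subsection{Control of the counting operators}
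Given $s\ge1$ and a standard box $X$, let $\mc D$ be the convex hull of the dual functions of order $s$ on $X$. It is compact, and $\mc D=-\mc D$. For $F\colon X\to\R$ put
\[\snorm F_*=\max_{\phi\in\mc D}\langle F,\phi\rangle.\]
Suppose that $|F|\le1$, and extend $F$ by zero to $\Z^n$. Taking $H=(X-X)^s$ in Definition~\ref{def:dual} shows that
\begin{equation}\label{eq:cubes}
\Big|\sum_{x\in\Z^n}\sum_{h\in(\Z^n)^s}w(h)\prod_{\omega\in\{0,1\}^s}F(x+\omega\cdot h)\Big|\le|X|\,|X-X|^s\snorm F_*
\end{equation}
for every $w$ with values in $[-1,1]$.

\begin{definition}\label{def:control}
Let $a\ge2$, and let $\mc C\subseteq(\Z^n)^k$ be a family of $k$-tuples preserved by all maps $x\mapsto x_0+t^\ell x$ with $t$ a positive integer. We call $\mc C$ \emph{$(s,a)$-controlled} if, for every standard box $X$ of width at least $a$, there is a random tuple $(x_1,\ldots,x_k)\in\mc C\cap X^k$ with the following properties.
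\begin{itemize}
\item[(i)] Each $x_i$ takes any given value with probability at most $a/|X|$.
\item[(ii)] For all $F_1,\ldots,F_k\colon X\to[-1,1]$, the form $\Lambda(F_1,\ldots,F_k)=\E\prod_iF_i(x_i)$ satisfies
\[|\Lambda(F_1,\ldots,F_k)|\le a\min_i\snorm{F_i}_*^{1/a}.\]
\end{itemize}
\end{definition}

These conditions persist when $a$ is increased.

\begin{lemma}\label{lem:linear}
Let $\ell=1$, and let $M_1,\ldots,M_k$ be as in Theorem~\ref{thm:matrix}. The tuples $(x+M_iy)_{i\le k}$ with $y\ne0$ form a $(k+1,a)$-controlled family, where $a$ depends only on the matrices. If $n=1$ and $M_i=i$, we can take $a=2^{O(k)}$.
\end{lemma}
\begin{proof}
Adding the same multiple of the identity to every $M_i$ does not change the family. We may therefore assume that the nonsingularity hypothesis still holds after adjoining $M_0=0$. Let $\mu\ge1$ bound the $\ell^\infty$ operator norms of the $M_i$.

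Let $X=\prod_j[N_j]$ have width $N$, and assume that $N$ exceeds $12\mu$ and all $|\det(M_i-M_j)|$. Choose $x$ uniformly from the integer points of $\prod_j(N_j/3,2N_j/3]$, and independently choose $y$ uniformly from $[\lfloor N/(4\mu)\rfloor]^n$. Then $x+M_iy\in X$, and (i) holds with constant $4^n$.

Put $s=k+1$ and take a prime $p\in[4N,8N]$. Including the cutoffs in $x$ and $y$, the form $\Lambda$ is $O(\mu)^n$ times an average over $(\F_p^n)^2$ of a product of $1$-bounded functions of the $s+1$ linear maps
\[y,\quad x+M_0y,\quad\ldots,\quad x+M_ky.\]
Each of these maps the kernel of any other isomorphically onto $\F_p^n$. Fix $i\ge1$, and shift $(x,y)$ by independent uniform elements of the kernels of the $s$ maps other than $x+M_iy$. We obtain an average of expressions $\E\,F_i(z+z_1+\cdots+z_s)\prod_jb_j(z_1,\ldots,z_s)$, in which $|b_j|\le1$ and $b_j$ does not depend on $z_j$. Now $s$ applications of Cauchy--Schwarz give
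\[|\Lambda(F_1,\ldots,F_k)|\le O(\mu)^n\Big(\E_{x,h_1,\ldots,h_s\in\F_p^n}\prod_\omega F_i(x+\omega\cdot h)\Big)^{2^{-s}}.\]
As $p\ge4N$, a cube modulo $p$ with all vertices in $X$ is a cube in $\Z^n$. By \eqref{eq:cubes}, the expression in parentheses is at most $\snorm{F_i}_*$. This proves (ii). When $M_i=i$ we have $\mu=k$, and all the determinants have modulus at most $k$.
\end{proof}

For powers we need Peluse's control of polynomial progressions by Gowers norms \cite[Theorem~6.1]{Pel20}. We use the version of Kravitz, Kuca, and Leng \cite[Theorem~1.6]{KKL24}, for the polynomials $iy^\ell$ in one dimension. Their conclusion is a lower bound for a box norm along $s$ progressions of length at least $Y^\ell$. Expanding that norm gives the following statement.

\begin{theorem}\label{thm:kkl}
For all $k,\ell$ there are $s,C\ge1$ with the following property. Let $\alpha>0$, let $Y$ be an integer with $C\alpha^{-C}\le Y\le(N/k)^{1/\ell}$, and let $F_0,\ldots,F_k\colon\Z\to[-1,1]$ be supported on $[N]$. If
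\[\Big|\sum_x\E_{y\in[Y]}\prod_{i=0}^kF_i(x+iy^\ell)\Big|\ge\alpha N,\]
then for each $i$ there is a probability measure $\nu$ on $\Z^s$, with $\nu(h)\le Y^{-\ell s}$ for all $h$, such that
\[\sum_{x,h}\nu(h)\prod_{\omega\in\{0,1\}^s}F_i(x+\omega\cdot h)\ge\alpha^CN/C.\]
\end{theorem}

\begin{lemma}\label{lem:power}
The tuples $(x+iy^\ell)_{1\le i\le k}$ with $y\ge1$ form an $(s,a)$-controlled family, for some $s,a=O_{k,\ell}(1)$.
\end{lemma}
\begin{proof}
The family has the required invariance. For $N\ge2k$, put $Y=\lfloor(N/(2k))^{1/\ell}\rfloor$ and choose $x\in[\lfloor N/2\rfloor]$ and $y\in[Y]$ independently and uniformly. Then (i) holds with constant $3$.

Suppose that $|\Lambda(F_1,\ldots,F_k)|=3\alpha>0$, and take $s,C$ from Theorem~\ref{thm:kkl}. If $Y\ge C\alpha^{-C}$, apply that theorem with $F_0$ the indicator function of the range of $x$. Since $Y^\ell\gg_{k,\ell}N$, the inequality \eqref{eq:cubes} with $w=Y^{\ell s}\nu$ gives $\snorm{F_i}_*\gg_{k,\ell}\alpha^C$.

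Otherwise $N\ll_{k,\ell}\alpha^{-C\ell}$. Taking $w$ and the $g_\omega$ to be indicator functions of single points, we get
\[\snorm{F_i}_*\ge(2N)^{-s-1}\snorm{F_i}_\infty\ge(2N)^{-s-1}\alpha.\]
In both cases $\snorm{F_i}_*\gg_{k,\ell}\alpha^{O_{k,\ell}(1)}$, which gives (ii).
\end{proof}

\subsection{Dense models and the density increment}
Let $\mc C$ be $(s,a)$-controlled, and call $A$ \emph{$\mc C$-free} if $\mc C\cap A^k=\emptyset$. Put $K_0=1+1/(4ak)$, let $b'$ be the least integer with $K_0^{b'}\ge20ak$, and set
\begin{equation}\label{eq:beta}
b=a(2k+2+b'),\qquad\beta=10b\beta_0\le(ak)^{O(1)}\ell2^{O(ns)}.
\end{equation}

\begin{lemma}\label{lem:increment}
Let $X$ be a standard box of width $N$, and let $A\subseteq X$ be a $\mc C$-free set of density $\delta$, where $\delta^\beta\log N\ge2^\beta$. There are $K\ge K_0$ and a balanced box $Q\subseteq X$ of width at least $N^{K^{-\beta}}$ in which $A$ has density greater than $K\delta$.
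\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:matrix} and \ref{thm:uniform} given Lemma~\ref{lem:increment}]
Suppose that a $\mc C$-free set satisfies $\delta^\beta\log N\ge2^\beta$. Pass to the box given by Lemma~\ref{lem:increment} and rescale it to a standard box. The new set is $\mc C$-free, and $\delta^\beta\log N$ has not decreased. We can therefore repeat this step indefinitely. That is impossible, because each step multiplies the density by at least $K_0$.

Hence every $\mc C$-free subset of $[N]^n$ has density less than $2(\log N)^{-1/\beta}$. Lemma~\ref{lem:power} now gives Theorem~\ref{thm:main}, and Lemma~\ref{lem:linear} gives Theorem~\ref{thm:matrix}. For Theorem~\ref{thm:uniform} we have $n=\ell=1$, $s=k+1$ and $a=2^{O(k)}$, so $\beta=2^{O(k)}$ by \eqref{eq:beta}.
\end{proof}

To prove Lemma~\ref{lem:increment} we construct the dense models. The function being modelled may be very large, so one $L^2$ approximation to a dual function is not enough. We use a nested sequence of partitions, whose accuracy improves faster than the averages of the function can grow.

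\begin{lemma}\label{lem:model}
Let $X$ be a standard box of width $N$, where $\log N\ge\delta^{-\beta}$, and let $f\colon X\to[0,1/\delta]$ have mean $1$. Suppose that for every $K\ge K_0$,
\begin{equation}\label{eq:spread}
\E_{x\in Q}f(x)\le K\qquad\text{for all balanced boxes }Q\subseteq X\text{ with }\wid(Q)\ge N^{K^{-\beta}}.
\end{equation}
Then for every $K\ge K_0$ there is $g\colon X\to[0,K]$ of mean $1$ with $\snorm{f-g}_*\le2K^{2-b}$.
\end{lemma}
\begin{proof}
If $K\ge1/\delta$, take $g=f$. Assume that $K<1/\delta$. The permitted functions $g$ form a compact convex set. By the minimax theorem, it is enough to find, for each $\phi\in\mc D$, a permitted $g$ with $\langle f-g,\phi\rangle\le2K^{2-b}$.

Put $\eta=K^{-b}$, so that $K^2\eta\le1/2$. Let $I\ge0$ be maximal with $K^{2^I}<1/\delta$. Starting from the trivial partition, apply Corollary~\ref{cor:dual} repeatedly to obtain successively finer partitions $\mc P_0,\ldots,\mc P_I$ into balanced boxes, such that
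\[\snorm{\phi-\Pi_i\phi}_2\le\eta^{2^i},\qquad\text{where }\Pi_i=\Pi_{\mc P_i}.\]
The total cost of $\mc P_i$ is at most
\[\eta^{-5\beta_0(1+2+\cdots+2^i)}\le(K^{2^i})^\beta\le\delta^{-\beta}\le\log N,\]
so all these applications are allowed. By \eqref{eq:spread}, we have $0\le\Pi_if\le K^{2^i}$. The same bound holds for $i=I+1$ if we let $\Pi_{I+1}$ be the identity. Thus $g=\Pi_0f$ is permitted, and
\[\langle f-g,\phi\rangle=\sum_{i=0}^I\langle\Pi_{i+1}f,\phi-\Pi_i\phi\rangle\le\sum_{i\ge0}(K^2\eta)^{2^i}\le2K^{2-b}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:increment}]
Suppose that there is no such box. Then $f=1_A/\delta$ satisfies \eqref{eq:spread}. Since $N\ge2^\beta\ge a$, Definition~\ref{def:control} supplies a form $\Lambda$ on $X$. We write $\Lambda(g)=\Lambda(g,\ldots,g)$.

For $j\ge1$ put $K_j=K_0^j$. Lemma~\ref{lem:model} gives functions $f_j\colon X\to[0,K_j]$ of mean $1$ with $\snorm{f-f_j}_*\le2K_j^{2-b}$, and we take $f_j=f$ once $K_j\ge1/\delta$.

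The function $u=1-f_1/K_0$ takes values in $[0,1]$, has mean at most $1/(4ak)$, and satisfies $f_1\ge1-u$. By (i),
\[\Lambda(f_1)\ge1-\sum_{i=1}^k\E\,u(x_i)\ge\frac34.\]

Next, $f_j$, $f_{j+1}$ and their difference are bounded in modulus by $K_j^2$, and $\snorm{f_{j+1}-f_j}_*\le4K_j^{2-b}$. Changing one argument at a time and applying (ii), we obtain
\[|\Lambda(f_{j+1})-\Lambda(f_j)|\le akK_j^{2k}(4K_j^{2-b})^{1/a}\le4akK_j^{-b'}\le4ak(20ak)^{-j}.\]
The sum of these errors over $j\ge1$ is less than $1/4$. Therefore $\Lambda(f)\ge1/2$. But $A$ is $\mc C$-free, so $\Lambda(f)=0$, a contradiction.
\end{proof}

\end{document}
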